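# The optimal isoperimetric Harnack inequality in finite dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The isoperimetric Harnack inequality of Bakry, Gentil and Ledoux compares $P_t\mathbf 1_A(x)$ with $P_t\mathbf 1_{A_r}(y)$. It involves one time and does not see the dimension. Under $CD(0,N)$ we find the optimal lower bound for $P_s\mathbf 1_{A_r}(y)$ in terms of $P_t\mathbf 1_A(x)$, for all times, distances and radii. For $s>t$ the bound is attained by Euclidean balls, in general off-centre. The inequalities of Bakry–Gentil–Ledoux, Li–Yau and Wang, and Brendle's isoperimetric inequality, are limits or consequences. For arbitrary $K$ we prove a two-time inequality that characterizes $CD(K,N)$ and reduces to that of Bakry–Gentil–Ledoux as $s\downarrow t$.

## 1. Introduction

Let $M$ be a complete connected $n$-dimensional Riemannian manifold without boundary. Let $V$ be smooth, $L=\Delta-\nabla V\cdot\nabla$ and $P_t=e^{tL}$. Fix a real $N>1$ with $N\ge n$. The condition $CD(K,N)$ is
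$$\Gamma_2(f):=\tfrac12L|\nabla f|^2-\nabla f\cdot\nabla Lf\ge K|\nabla f|^2+\tfrac1N(Lf)^2 .$$
Equivalently, $\mathrm{Ric}+\nabla^2V-\frac{dV\otimes dV}{N-n}\ge K$, with $V$ constant if $N=n$. It implies $P_t1=1$.

Put $A_r=\{d(\cdot,A)<r\}$ for $r>0$, and $A_0=A$. Let $\Phi$ be the standard normal distribution function and $I=\Phi'\circ\Phi^{-1}$. Set
$$T(t)=\frac{e^{2Kt}-1}{2K},\qquad \kappa(t)=\frac{1-e^{-2Kt}}{K},\qquad \tau(t)=\Big(\int_0^t\kappa\Big)^{1/2}.$$
For $K=0$ these mean $T=\tau=t$ and $\kappa=2t$.

### Known results

Under $CD(K,\infty)$, Bakry and Ledoux [BL1] proved the following for Borel $f:M\to[0,1]$ and Borel $A$ (see [BGL, Proposition 2.1 and (18)]):
$$2T(t)|\nabla P_tf|^2\le I(P_tf)^2-(P_tI(f))^2,\tag{1}$$
$$\Phi^{-1}(P_t\mathbf 1_{A_r})\ge\Phi^{-1}(P_t\mathbf 1_A)+r/\sqrt{\kappa(t)}.\tag{2}$$
We use both. Bakry, Gentil and Ledoux [BGL, (18)–(19)] combined them to obtain
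$$\Phi^{-1}(P_t\mathbf 1_{A_r}(y))\ge\Phi^{-1}(P_t\mathbf 1_A(x))+\frac{r-e^{-Kt}d(x,y)}{\sqrt{\kappa(t)}}.\tag{3}$$
The case $r=e^{-Kt}d(x,y)$ is their main result, Theorem 3.2.

The underlying Gaussian estimates have since been extended to $RCD(K,\infty)$ spaces [AM] and to Ricci flows [Ba, Ko]. These results are again dimension-free.

The known comparisons between different times under $CD(K,N)$ include:

- the Li–Yau inequality and its refinements [LY, LX, BBG2];
- entropic and hypercontractive inequalities [BL2, BBG1, W2];
- space-time Wasserstein bounds [BGL, Ku, EKS].

They control particular functionals of the two heat kernels. To my knowledge, the optimal two-time analogue of (3) has not been found before, even in $\mathbb R^N$ when $r>0$.

### New results

Let $G$ be standard normal and let $Y$ be an independent $\chi^2_{N-1}$ variable. Define
$$U(t,\xi,R)=\mathbb P\big((\xi+\sqrt{2t}\,G)^2+2tY\le R^2\big).$$
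For integer $N$, this is the heat flow of $\mathbf 1_{B(0,R)}$ in $\mathbb R^N$, evaluated at distance $\xi$ from the origin. Subscripts on $U$ denote partial derivatives.

**Theorem 1.** *Assume $CD(0,N)$. Let $t,R>0$, $\xi\ge0$, $\alpha,\beta\ge1$ and $d(x,y)\le(\alpha-1)\xi$. For every Borel set $A$,*
$$P_t\mathbf 1_A(x)\ge U(t,\xi,R)\quad\Longrightarrow\quad P_{\alpha\beta t}\mathbf 1_{A_{(\beta-1)R}}(y)\ge U(\alpha\beta t,\alpha\xi,\beta R).$$

In $\mathbb R^N$ both inequalities are equalities for $A=B(0,R)$, $x=\xi e_1$, $y=\alpha\xi e_1$.

The parameters cover all possible data. Given $0<t<s$, $d,r\ge0$ and $a\in(0,1)$, we can solve
$$\alpha\beta=s/t,\qquad(\alpha-1)\xi=d,\qquad(\beta-1)R=r,\qquad U(t,\xi,R)=a$$
as follows.

- If $d,r>0$, let $\beta$ run over $(1,s/t)$. Then $U(t,\xi,R)$ runs from $1$ to $0$.
- If $r=0$, take $\beta=1$ and vary $R$.
- If $d=0<r$, put $R_0=rt/(s-t)$. When $a\le U(t,0,R_0)$, take $\alpha=1$, $R=R_0$ and vary $\xi$. Otherwise take $\xi=0$ and vary $R>R_0$.

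Thus, for integer $N$, **Theorem 1 gives the exact minimum of $P_s\mathbf 1_{A_r}(y)$ over all $CD(0,N)$ manifolds, points and sets with $d(x,y)=d$ and $P_t\mathbf 1_A(x)=a$.** For $s<t$ one applies the theorem to $M\setminus A_r$, whose $r$-neighbourhood misses $A$.

For example, when $N=2$ and $d=r=0$ the minimum is $1-(1-a)^{t/s}$. The Li–Yau inequality gives only $at/s$.

For general $K$, put $\ell(t,s)=\int_t^s\tau'\sqrt{T/\tau}$. This equals $s-t$ when $K=0$.

**Theorem 2.** *Assume $CD(K,N)$. Let $0<t<s$, $R>0$, $v\ge0$ and $d(x,y)\le v\,\ell(t,s)$. For every Borel $f:M\to[0,1]$,*
$$P_tf(x)\ge U(\tau(t),v\tau(t),R)\quad\Longrightarrow\quad P_sf(y)\ge U(\tau(s),v\tau(s),R).\tag{4}$$
*Conversely, if $P_t1=1$ and (4) always holds, then $CD(K,N)$ holds.*

For $f=\mathbf 1_A$, combining (4) with (2) gives
$$\Phi^{-1}(P_s\mathbf 1_{A_r}(y))\ge\Phi^{-1}\big(U(\tau(s),v\tau(s),R)\big)+r/\sqrt{\kappa(s)}.\tag{5}$$
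We check in Section 6 that (5) tends to (3) as $s\downarrow t$, for every $K$. Optimality is claimed only for $K=0$.

Both theorems rest on a differential Harnack inequality for bounded solutions.

**Theorem 3.** *Assume $CD(K,N)$. Let $f:M\to[0,1]$ be Borel, $u=P_tf$, $\xi\ge0$ and $R>0$. At any point where $u(t,x)=U(\tau(t),\xi,R)$,*
$$\frac{\tau}{\tau'}\,\partial_tu-\xi\sqrt{T/\tau}\,|\nabla u|\ \ge\ \tau U_t(\tau,\xi,R)+\xi U_\xi(\tau,\xi,R).\tag{6}$$

Replace $f$ by $\varepsilon f$, let $\varepsilon\to0$ and optimize in $\xi$. Then (6) becomes the inequality of Li and Xu [LX], which is the Li–Yau inequality when $K=0$. Our time weights are theirs. Comparison with a one-dimensional model by the maximum principle is in the spirit of Kröger and of Bakry–Qian [BQ].

## 2. The model

Let $J(z)=\mathbb Ee^{zX}$, where $X$ has density proportional to $(1-x^2)^{(N-3)/2}$ on $(-1,1)$. This normalized Bessel function is even and satisfies $J\ge1$ and $J''+\frac{N-1}zJ'=J$.

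The function $\theta=J'/J$ is the mean of an exponential tilt of $X$, and $\theta'$ is its variance. Hence $\theta$ is odd, $\theta'>0$, $|\theta|<1$ and $\theta(+\infty)=1$.

We use the classical formulas for the noncentral chi law, which is the transition law of the Bessel process. With $c_N=2^{1-N}/\Gamma(N/2)$,
$$q(t,\xi,R):=U_R=c_Nt^{-N/2}R^{N-1}e^{-(\xi^2+R^2)/4t}J(\xi R/2t),\tag{7}$$
$$U_t=U_{\xi\xi}+\tfrac{N-1}{\xi}U_\xi,\qquad U(c^2t,c\xi,cR)=U(t,\xi,R),\tag{8}$$
$$\int_0^\infty e^{\lambda\rho^2/4t}q(t,\xi,\rho)\,d\rho=(1-\lambda)^{-N/2}\exp\frac{\lambda\xi^2}{4t(1-\lambda)}\qquad(\lambda<1).\tag{9}$$
In particular $U$ is a smooth function of $(t,\xi^2,R)$, and $2tU_t+\xi U_\xi+RU_R=0$.

The equation for $J$ gives
$$\partial_R\big(\theta(\xi R/2t)\,q\big)=q\,\frac{\xi-R\theta}{2t}=-q_\xi .$$
Integrating in $R$ yields the basic identity
$$U_\xi=-\theta(\xi R/2t)\,U_R.\tag{10}$$

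So $U$ decreases in $\xi\ge0$, and it increases when $\xi$ and $R$ are increased by the same amount. For $\xi\ge0$ and $0<\rho\le R$, this and $J\ge1$ give
$$U(t,\xi,R)\ge U\big(t,(\xi-R)_++\rho,\rho\big)\ge\frac{c_N\rho^N}{Nt^{N/2}}\exp\Big(-\frac{((\xi-R)_++\rho)^2+\rho^2}{4t}\Big).\tag{11}$$

We also have
$$0\le\Phi\Big(\frac{R-\xi}{\sqrt{2t}}\Big)-U(t,\xi,R)\longrightarrow0\quad\text{as }R/\sqrt t\to\infty,\text{ uniformly in }\xi\ge0.\tag{12}$$
The first inequality holds for all parameters, by the definition of $U$. For the limit take $2t=1$ and $R\ge1$. The event defining $U$ occurs whenever $Y\le\sqrt R$, $G\ge1-R$ and $\xi+G\le R-R^{-1/2}$. So the difference is at most $\mathbb P(Y>\sqrt R)+\Phi(1-R)+R^{-1/2}$.

**Lemma 4.** *For each $t>0$, the map $(\xi,R)\mapsto(a,p)=(U,-U_\xi)$ is a diffeomorphism from $\mathbb R\times(0,\infty)$ onto $\{0<a<1,\ |p|<I(a)/\sqrt{2t}\}$. Define $W$ by*
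$$W(t,U,-U_\xi)=U_t.\tag{13}$$
*Then $W$ is smooth and even in $p$, and*
$$W(t,a,p)=t^{-1}W(1,a,\sqrt t\,p),\qquad W(t,a,0)<0,\qquad W_p=\xi/t,\qquad W_{pp}>0.\tag{14}$$
*Moreover, for $p>0$ and all real $b,m$,*
$$Q(b,m):=\frac{W_p\,(b-m)^2}{(N-1)p}+W_{aa}p^2+2W_{ap}pm+W_{pp}m^2\ \ge\ W_t-\frac2t(b-W).\tag{15}$$

*Proof.* Since $U$ increases strictly from $0$ to $1$ in $R$, the pair $(\xi,a)$ is a global coordinate system. By (10), the $\xi$-derivative at fixed $a$ is $\mathcal D=\partial_\xi+\theta\,\partial_R$. Differentiating (10) in $\xi$ and in $t$ gives
$$\mathcal Dp=\theta'q\,\frac R{2t}>0,\qquad \mathcal DU_t=\theta'q\,\frac{\xi R}{2t^2}=\frac\xi t\,\mathcal Dp .$$

At fixed $a$, the function $p=\theta q$ is odd in $\xi$. As $\xi\to\infty$, (12) gives $R-\xi\to\sqrt{2t}\,\Phi^{-1}(a)$. The standard asymptotics
$$J(z)\sim\Gamma(N/2)\,2^{N/2-1}(2\pi)^{-1/2}z^{-(N-1)/2}e^z$$
then give $p\to I(a)/\sqrt{2t}$. This proves the first assertion.

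It also follows that $W_p=\xi/t$ and $W_{pp}=1/(t\,\mathcal Dp)>0$. The scaling of $W$ comes from (8). At $\xi=0$ we have $U_t=-Rq/2t<0$. This proves (14).

For (15), note that $p>0$ means $\xi>0$, so $Q$ is a convex quadratic function of $(b,m)$. We compute its tangent plane at $(b_0,m_0)=(U_t,U_{\xi\xi})$. There $b_0=W$ and $b_0-m_0=-(N-1)p/\xi$.

Apply the operator $\partial_t-\partial_\xi^2-\frac{N-1}\xi\partial_\xi$ to (13), at fixed $R$. It annihilates $U$ and $U_t$, and it sends $p=-U_\xi$ to $-(N-1)p/\xi^2$. Since $p_\xi=-m_0$, we get
$$0=W_t-W_p\frac{(N-1)p}{\xi^2}-W_{aa}p^2-2W_{ap}pm_0-W_{pp}m_0^2=W_t-Q(b_0,m_0).$$

Next, differentiating $W_p(t,U,-U_\xi)=\xi/t$ in $\xi$ gives $W_{ap}p+W_{pp}m_0=-1/t$. Therefore
$$\partial_mQ(b_0,m_0)=\frac{2W_p}\xi-\frac2t=0,\qquad\partial_bQ(b_0,m_0)=-\frac{2W_p}{\xi}=-\frac2t .$$
So (15) says that $Q$ lies above its tangent plane. ∎

## 3. Two standard tools

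Write $\Box=\partial_t-L$. Fix $o\in M$ and let $\varrho=d(o,\cdot)$. Under $CD(K,N)$, Laplacian comparison [Q] gives
$$L\varrho\le\frac{N-1}{\varrho}+\sqrt{(N-1)K_-}\quad\text{on }M\setminus\{o\}$$
in Calabi's barrier sense. This means that at each point there are smooth local functions touching from above that satisfy the inequality up to an arbitrarily small error.

For a large constant $C$, the function $\psi(t,x)=\sqrt{1+\varrho(x)^2}+Ct$ therefore satisfies $\Box\psi\ge1$ in the barrier sense.

**Minimum principle.** *Let $Z$ be bounded and continuous on $(0,t_0]\times M$. Suppose $\Box Z\ge0$ in the barrier sense and $\liminf Z\ge0$ at each point of $\{0\}\times M$. Then $Z\ge0$.*

Otherwise, for small $\varepsilon>0$, the function $Z+\varepsilon\psi$ attains a negative minimum at a positive time. This contradicts $\Box(Z+\varepsilon\psi)\ge\varepsilon$.

**Comparison for balls** (compare Cheeger–Yau [CY]). *Under $CD(0,N)$, for all $o,x\in M$,*
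$$P_t\mathbf 1_{B(o,R)}(x)\ge U(t,d(o,x),R).\tag{16}$$

Let $R_1<R$. Away from $o$, Laplacian comparison, (8) and $U_\xi\le0$ show that $-U(t,\varrho,R_1)$ is a barrier supersolution. At $o$ this function is smooth, and applying $\Box$ gives $-(N-n)U_{\xi\xi}(t,0,R_1)\ge0$. Apply the minimum principle to $P_t\mathbf 1_{B(o,R)}-U(t,\varrho,R_1)$ and let $R_1\uparrow R$.

## 4. The differential inequality and its integration

### Proof of Theorem 3

First let $f=\varepsilon+g$, where $g\in C_c^\infty(M)$ and $0\le g\le1-2\varepsilon$. Then $\partial_tu=P_tLg$ is bounded. By (1),
$$\varepsilon\le u\le1-\varepsilon,\qquad 2T|\nabla u|^2\le I(u)^2-I(\varepsilon)^2.$$
So $(u,\sqrt T|\nabla u|)$ stays in a compact subset of the domain of $W(1,\cdot,\cdot)$. The function
$$\omega=W(T(t),u,|\nabla u|)$$
is thus well defined, and $T\omega$ is bounded. It is smooth because $W$ is smooth and even in $p$. We claim that
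$$\Box\omega\le\frac2T\,\partial_tu-\Big(\frac2T+2K\Big)\omega.\tag{17}$$

Consider a point where $p=|\nabla u|>0$. Choose an orthonormal basis with $e_1=\nabla u/p$, write $u_{ij}$ for the Hessian and put $m=u_{11}$. Then $\nabla u\cdot\nabla p=pm$ and $|\nabla p|^2=\sum_ju_{1j}^2\ge m^2$. Bochner's formula and the Cauchy–Schwarz inequality give
$$-p\,\Box p=\Gamma_2(u)-|\nabla p|^2\ge Kp^2+\sum_{j\ge2}u_{jj}^2+\frac{(\nabla V\cdot\nabla u)^2}{N-n}\ge Kp^2+\frac{(Lu-m)^2}{N-1}.$$
The term containing $V$ is omitted if $N=n$.

Evaluate $W$ and its derivatives at $(T,u,p)$. Using $W_p,W_{pp}>0$ and then (15),
$$\begin{aligned}\Box\omega&=T'W_t+W_p\,\Box p-W_{aa}p^2-2W_{ap}pm-W_{pp}|\nabla p|^2\\&\le T'W_t-KpW_p-Q(\partial_tu,m)\\&\le(T'-1)W_t-KpW_p+\frac2T(\partial_tu-\omega).\end{aligned}$$
Now $T'-1=2KT$, and the scaling in (14) gives $2TW_t=pW_p-2W$. This proves (17) on $\{\nabla u\ne0\}$, and by continuity on its closure in space-time.

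Off that closure, $u$ is locally constant and $\Box\omega=-(2K+1/T)\omega$. Since $\omega<0$ there, (17) holds there too.

Put $h=\kappa T/2=\sinh^2(Kt)/K^2$, so that $h'=(2/T+2K)h$. By (17),
$$\Box(h\omega)\le\kappa\,\partial_tu=\Box(\tau^2\partial_tu).$$
On bounded time intervals, the supersolution $\tau^2\partial_tu-h\omega$ is $O(t)$ uniformly in $x$. By the minimum principle it is nonnegative. Since $\kappa=2\tau\tau'$, this says
$$\frac\tau{\tau'}\,\partial_tu\ge T\,W(T,u,|\nabla u|)=\tau\,W\big(\tau,u,\sqrt{T/\tau}\,|\nabla u|\big).$$

Suppose $u=U(\tau,\xi,R)$. The convex function $W(\tau,u,\cdot)$ has value $U_t$ and slope $\xi/\tau$ at the point $-U_\xi$. Bounding it below by this tangent line gives (6).

A Borel $f:M\to[0,1]$ is an almost everywhere limit of functions $f_k$ of the form above. Then $P_tf_k\to P_tf$ boundedly and pointwise. By interior parabolic estimates the derivatives converge too, for $t>0$. For fixed $\xi$, the radius $R$ depends continuously on $u(t,x)\in(0,1)$. Hence (6) passes to the limit. ∎

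### Proof of (4)

The cases $f=0$ a.e. and $f=1$ a.e. are trivial, so assume $0<u<1$. Join $x$ to $y$ by a smooth curve $(x_\sigma)_{t\le\sigma\le s}$ with speed at most $v\tau'\sqrt{T/\tau}$. Define $R(\sigma)$ by
$$u(\sigma,x_\sigma)=U(\tau(\sigma),v\tau(\sigma),R(\sigma)).$$
Differentiate, and use (6) with $\xi=v\tau$, multiplied by $\tau'/\tau$:
$$U_R\,R'\ge\partial_tu-v\tau'\sqrt{T/\tau}\,|\nabla u|-\tau'(U_t+vU_\xi)\ge0 .$$
So $R(s)\ge R(t)$, which proves (4). ∎

The converse in Theorem 2 is proved in Section 6.

## 5. Proof of Theorem 1

Here $K=0$. Applying (4) with $v=\xi/t$ and $s=\alpha t$ gives $P_{\alpha t}\mathbf 1_A(y)\ge U(\alpha t,\alpha\xi,R)$. It therefore suffices to treat $\alpha=1$, $x=y$ and $\beta>1$.

Let $A\ne M$ be compact and of positive measure. Fix $0<r<r'$, $s_0>0$ and $\varepsilon\in(0,1)$. Put
$$u(t,x)=(1-\varepsilon)P_t\mathbf 1_A(x),\qquad w(s,x)=P_s\mathbf 1_{A_{r'}}(x).$$
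Given $s,R>0$, define $t=t(s,R)$ by
$$R/t=(R+r)/s.\tag{18}$$
Let $\mathcal S$ be the set of $(x,s,R,\xi)\in M\times(0,s_0]\times(0,\infty)\times[0,\infty)$ such that $U(t,\xi,R)\le u(t,x)$.

**Claim.** On $\mathcal S$,
$$Z:=w(s,x)+\varepsilon\psi(s,x)-U(s,\xi,R+r)\ge0 .$$

Suppose instead that $\inf_{\mathcal S}Z<0$.

**Step 1: the infimum is attained.** Take a minimizing sequence. The points $x_k$ are bounded because of $\psi$. Along a subsequence, $(x_k,s_k,t_k,R_k,\xi_k)\to(x,s,t,R,\xi)$, with $R,\xi\in[0,\infty]$. By (18),
$$R_k=\frac{rt_k}{s_k-t_k}\ge\frac{rt_k}{s_0}.$$
Write $U_k=U(s_k,\xi_k,R_k+r)$. In each degenerate case we show that $\limsup\,(U_k-w(s_k,x_k))\le0$, which contradicts $\inf Z<0$.

*Case $t=0$.* Let $D=d(x,A)$. By (16) and (9), for every $\lambda\in(0,1)$,
$$U(t_k,\xi_k,R_k)\le u(t_k,x_k)\le1-U(t_k,0,d(x_k,A))\le(1-\lambda)^{-N/2}e^{-\lambda d(x_k,A)^2/4t_k}.$$
Compare this with (11) for $\rho=rt_k/s_0$. Take logarithms, multiply by $4t_k$, and let $k\to\infty$ and then $\lambda\uparrow1$. We obtain
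$$\liminf\,(\xi_k-R_k)_+\ge D .$$
There are three subcases.

- If $s>0$, then $R=0$ and $\xi\ge D$. So $\limsup U_k\le U(s,D,r)\le w(s,x)$, by (16) at a point of $A$ nearest to $x$.
- If $s=0$ and $D<r'$, then $w(s_k,x_k)\to1$.
- If $s=0$ and $D\ge r'$, then $\liminf(\xi_k-R_k-r)>0$. So $U_k\to0$ by the first inequality in (12).

*Case $t>0$, $R=\infty$.* Then $s=t$. We may assume $\Phi((R_k-\xi_k)/\sqrt{2t_k})\to a\in[0,1]$. By (12), $a\le P_t\mathbf 1_A(x)$. By (12) and (2),
$$U_k\to\Phi\big(\Phi^{-1}(a)+r/\sqrt{2t}\big)\le w(t,x).$$

*Case $t>0$, $R<\infty$, $\xi=\infty$.* Then $U_k\to0$.

In the remaining case the limit belongs to $\mathcal S$ and minimizes $Z$. We now work at this minimizer. Unless arguments are shown, $U$ is evaluated at $(t,\xi,R)$ and $u$ at $(t,x)$.

**Step 2: $u=U$ and $\partial_tu\le U_t$.** Use the variable $\zeta=\xi^2$. By (10),
$$\partial_\zeta U=-c\,U_R,\qquad c=\frac{\theta(\xi R/2t)}{2\xi}>0,$$
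where $c=\theta'(0)R/4t$ if $\xi=0$. By (18), the same identity holds at $(s,\xi,R+r)$ *with the same $c$*.

Fix $\eta\in(0,1)$. Keep $x$ and $s$ fixed, increase $R$ at unit speed, and increase $\zeta$ at speed $(1-\eta)/c$. Then $t$ increases at speed $\dot t=sr/(R+r)^2>0$, and initially
$$\dot Z=-\eta\,U_R(s,\xi,R+r)<0,\qquad \dot U-\dot u=\eta\,U_R+(U_t-\partial_tu)\,\dot t .$$
By minimality, this motion leaves $\mathcal S$ immediately. So $U=u$, and the second expression is nonnegative. Let $\eta\downarrow0$.

**Step 3: $\xi>0$ and $|\nabla u|\le|U_\xi|$.** By (7) and scaling,
$$-\frac{U}{U_t}(t,0,R)=\frac{2tU}{Rq}(t,0,R)=2t\int_0^1\sigma^{N-1}e^{R^2(1-\sigma^2)/4t}\,d\sigma .$$
Hence $(U_t/U)(t,0,R)$ is strictly increasing in $R$.

Suppose $\xi=0$. Then $P_t\mathbf 1_A(x)=u/(1-\varepsilon)=U(t,0,R^*)$ for some $R^*>R$. Theorem 3, applied to $\mathbf 1_A$, gives
$$\frac{\partial_tu}u\ge\frac{U_t}U(t,0,R^*)>\frac{U_t}U(t,0,R).$$
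This contradicts Step 2, so $\xi>0$.

Theorem 3 for $u$, together with Step 2, now gives
$$\xi\,(|\nabla u|+U_\xi)\le t\,(\partial_tu-U_t)\le0 .$$

**Step 4: the contradiction.** Freeze the constants $b=R/t$ and $\delta=s-t=r/b$. Put $H(t',\xi')=U(t',\xi',bt')$. By (8) and (10),
$$H_t=H_{\xi\xi}+\Big(\frac{N-1}{\xi'}-\frac b{\theta(b\xi'/2)}\Big)H_\xi .$$
The coefficients do not depend on time, so $H(t'+\delta,\xi')$ solves the same equation.

Since $H_\xi<0$, the relation
$$F(t',H(t',\xi'))=H(t'+\delta,\xi')$$
defines a smooth function $F(t',a)$ near $(t,u)$. Substituting into the equation gives $F_t=F_{aa}H_\xi^2$.

By (7) and (10), the Bessel factors cancel in
$$F_a=\frac{H_\xi(t'+\delta,\xi')}{H_\xi(t',\xi')}=C(t')\exp\Big(\frac{\xi'^2}4\Big(\frac1{t'}-\frac1{t'+\delta}\Big)\Big),\qquad C(t')>0 .$$
This increases with $\xi'$, while $a=H$ decreases. So $F_{aa}\le0$. At $(t,x)$, Step 3 gives
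$$\Box\,[F(\cdot,u)]=F_{aa}\,(U_\xi^2-|\nabla u|^2)\le0.\tag{19}$$

For $(t',x')$ near $(t,x)$ with $t'\le t$, define $\xi'>0$ by $H(t',\xi')=u(t',x')$. Then $(x',t'+\delta,bt',\xi')\in\mathcal S$, and the value of $Z$ there is
$$(w+\varepsilon\psi)(t'+\delta,x')-F(t',u(t',x')).$$
So this function has a local minimum at $(t,x)$ relative to $\{t'\le t\}$. But $\Box w=0$ and (19) show that it satisfies $\Box\ge\varepsilon$ at that point, in the barrier sense. This contradiction proves the Claim.

**Conclusion.** Let $A$ be Borel with $P_t\mathbf 1_A(x)\ge U(t,\xi,R)$, and let $0<R_1<R$. Choose a compact $A'\subset A$ with $P_t\mathbf 1_{A'}(x)>U(t,\xi,R_1)$. If $A'=M$ there is nothing to prove.

Otherwise apply the Claim to $A'$, with $r=(\beta-1)R_1$, $r'=(\beta-1)R$ and $s_0=\beta t$. For all small $\varepsilon$, the point $(x,\beta t,R_1,\xi)$ lies in $\mathcal S$. Letting $\varepsilon\downarrow0$ gives
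$$P_{\beta t}\mathbf 1_{A_{(\beta-1)R}}(x)\ge U(\beta t,\xi,\beta R_1).$$
Let $R_1\uparrow R$. ∎

## 6. Consequences, and the converse in Theorem 2

### The equal-time limit

Let $d=d(x,y)>0$ and $0<P_t\mathbf 1_A(x)<1$. In (4) take $v=d/\ell(t,s)$, and choose $R$ so that the hypothesis is an equality. As $s\downarrow t$,
$$v\to\infty,\qquad R\to\infty,\qquad v(\tau(s)-\tau(t))\to d\sqrt{\tau(t)/T(t)}.$$
By (12), the right side of (5) tends to
$$\Phi^{-1}(P_t\mathbf 1_A(x))-\frac d{\sqrt{2T(t)}}+\frac r{\sqrt{\kappa(t)}}.$$
Since $2T=e^{2Kt}\kappa$, this is (3).

### Comparison of all divergences

Let $\mu=P_t(x,\cdot)$, $\nu=P_s(y,\cdot)$ and $\Lambda=d\nu/d\mu$, where $t<s$. Put
$$\tau_1=\tau(t),\qquad\tau_2=\tau(s),\qquad v=d(x,y)/\ell(t,s),\qquad D=v(\tau_2-\tau_1).$$
Let $\rho$ have density $q(\tau_1,v\tau_1,\cdot)$, and set
$$\Lambda_0=\frac{q(\tau_2,v\tau_2,\rho)}{q(\tau_1,v\tau_1,\rho)}=\Big(\frac{\tau_1}{\tau_2}\Big)^{N/2}\exp\Big(\frac{\rho^2}{4\tau_1}-\frac{\rho^2}{4\tau_2}-\frac{D^2}{4(\tau_2-\tau_1)}\Big).$$
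For integer $N$, this has the law of the likelihood ratio of two heat kernels of $\mathbb R^N$, at times $\tau_1,\tau_2$ and with centres at distance $D$.

**Corollary 5.** *Under $CD(K,N)$, $\int\varphi(\Lambda)\,d\mu\le\mathbb E\varphi(\Lambda_0)$ for every convex $\varphi:(0,\infty)\to\mathbb R$.*

*Proof.* For $c>0$ let $A=\{\Lambda<c\}$. Choose $R\in[0,\infty]$ with $\mu(A)=U(\tau_1,v\tau_1,R)$. By (4), whose endpoint cases are trivial,
$$\int(c-\Lambda)_+\,d\mu=c\mu(A)-\nu(A)\le\mathbb E\big[(c-\Lambda_0)\mathbf 1_{\rho\le R}\big]\le\mathbb E(c-\Lambda_0)_+ .$$
Both variables have mean one, so the same holds for $(\,\cdot-c)_+$. Every convex $\varphi$ is an affine function plus a positive mixture of these two kinds of functions. ∎

This is a comparison of experiments in Blackwell's sense. When $\mathrm{Ric}\ge0$ and $n\ge2$, it says that total variation, relative entropy and every other $\varphi$-divergence between two heat kernels is at most its value in $\mathbb R^n$, for the same times and distance.

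By (9), whenever $\bar\tau=k\tau_1+(1-k)\tau_2>0$,
$$\mathbb E\Lambda_0^k=\Big(\frac{\tau_1^k\tau_2^{1-k}}{\bar\tau}\Big)^{N/2}\exp\frac{k(k-1)D^2}{4\bar\tau}.\tag{20}$$
For $K=0$, $p>1$ and $f\ge0$, Hölder's inequality and the choice $k=-1/(p-1)$ give
$$(P_tf(x))^p\le\Big[\frac{s^p}t\Big(\frac{p-1}{ps-t}\Big)^{p-1}\Big]^{N/2}\exp\Big(\frac{p\,d(x,y)^2}{4(ps-t)}\Big)\,P_s(f^p)(y).$$
This becomes Wang's Harnack inequality [W1] as $s\downarrow t$, and that of Li and Yau as $p\downarrow1$.

### Proof of the converse in Theorem 2

The proof of Corollary 5 used only (4) and $P_t1=1$. Let $f\in C_c^\infty(M)$ and $u=P_tf$. For $s$ close to $t$, Cauchy–Schwarz and Corollary 5 give
$$(P_sf(y)-P_tf(x))^2\le\mathrm{Var}_\mu(f)\,(\mathbb E\Lambda_0^2-1).$$
Take $s=t+\varepsilon$ and $y=\exp_x(\varepsilon X)$, and let $\varepsilon\downarrow0$. By (20),
$$(Lu+X\cdot\nabla u)^2\le\mathrm{Var}_\mu(f)\Big(\frac N2\Big(\frac{\tau'}\tau\Big)^2+\frac{|X|^2}{2T}\Big).$$
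Optimizing over $X\in T_xM$ yields
$$P_t(f^2)-u^2\ge2T|\nabla u|^2+\frac2N\Big(\frac\tau{\tau'}\Big)^2(Lu)^2 .$$
As $t\to0$, the left side is $2t|\nabla u|^2+2t^2\Gamma_2(f)+o(t^2)$. Also $T=t+Kt^2+O(t^3)$ and $\tau/\tau'\sim t$. Comparing the terms of order $t^2$ gives $CD(K,N)$. ∎

### The sharp bound on the time derivative

**Corollary 6.** *Under $CD(0,N)$, for bounded Borel $f$,*
$$\|t\,LP_tf\|_\infty\le\frac{2\,(N/2e)^{N/2}}{\Gamma(N/2)}\,\|f\|_\infty .$$
*The constant is attained in $\mathbb R^N$.*

*Proof.* With $z=R^2/4t$ we have $tU_t(t,0,R)=-z^{N/2}e^{-z}/\Gamma(N/2)$. This is smallest at $z=N/2$. Normalize $\|f\|_\infty=1$ and apply (6) with $\xi=0$ to $(1\pm f)/2$. Equality holds at the origin for $f=2\cdot\mathbf 1_{B(0,\sqrt{2Nt})}-1$. ∎

### An isoperimetric property of all balls in Gauss space

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$, $n\ge2$, and let $\gamma^+(A)=\liminf_{r\downarrow0}(\gamma(A_r)-\gamma(A))/r$.

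**Corollary 7.** *Let $B$ be a ball of radius $R$ with any centre. If $A$ is closed and $\gamma(A)=\gamma(B)$, then*
$$\gamma^+(A)+\frac1{2R}\int_A|z|^2\,d\gamma\ \ge\ \gamma^+(B)+\frac1{2R}\int_B|z|^2\,d\gamma .$$
*In particular, every ball minimizes Gaussian boundary measure among closed sets with the same Gaussian measure and second moment.*

*Proof.* Theorem 1 with $t=\frac12$, $\alpha=1$ and $\beta=1+r/R$ gives $P_{\beta/2}\mathbf 1_{A_r}(0)\ge P_{\beta/2}\mathbf 1_{B_r}(0)$. Uniformly over Borel sets $E$,
$$P_{\beta/2}\mathbf 1_E(0)=\gamma(E)+\frac r{2R}\int_E(|z|^2-n)\,d\gamma+O(r^2).$$
Subtract $\gamma(A)=\gamma(B)$, divide by $r$ and let $r\downarrow0$. ∎

### The large-time limit

Let $L=\Delta$, $n\ge2$ and $\mathrm{Ric}\ge0$. Let $\omega_n$ be the volume of the Euclidean unit ball, and suppose that $\vartheta=\lim_{\rho\to\infty}|B(x,\rho)|/(\omega_n\rho^n)>0$. P. Li [L] proved that the heat kernel satisfies $(4\pi t)^{n/2}p_t(x,z)\to1/\vartheta$ as $t\to\infty$. The convergence is monotone by [LY].

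Hence $(4\pi t)^{n/2}P_t\mathbf 1_A(x)\to|A|/\vartheta$, while $(4\pi t)^{n/2}U(t,0,R)\to\omega_nR^n$ for $N=n$. If $\vartheta\omega_nR^n<|A|$, Theorem 1 applies for large $t$ with $\xi=0$, $\alpha=1$ and $\beta=1+r/R$. It gives $|A_r|\ge\vartheta\omega_n(R+r)^n$. So, for $0<|A|<\infty$,
$$|A_r|^{1/n}\ge|A|^{1/n}+(\vartheta\omega_n)^{1/n}\,r .$$
This is the known sharp isoperimetric inequality of Brendle [Br] and Balogh–Kristály [BK], in neighbourhood form. Thus (3) with $K=0$ and this inequality are the equal-time and large-time limits of Theorem 1.
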